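\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVect}{\mathrm{sVec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
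\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\RT}{\operatorname{RT}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Link components and modular tensor categories]{The number of link components needed\\ to determine a modular tensor category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luo and Tian showed that colored links with at most two components do not determine a modular tensor category. We find the number of components that does. Let $r\ge1$ be least such that the group of invertible objects is generated by $r$ elements. We prove that the $S$-matrix and the Reshetikhin--Turaev invariants of $r$-component links determine the category up to ribbon equivalence, and that for every $r$ this fails with $r-1$ components. In particular, $S$ and the knot invariants suffice whenever the invertible objects form a cyclic group. The main tool is a braided trace identity that removes closed components from a link. For pseudo-unitary categories no colors are needed: the partition functions of surgeries on $r$-component links determine the category. If the unit is the only invertible object, the integral homology spheres obtained by $+1$ surgery on knots already do so.
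\end{abstract}

\maketitle

\tableofcontents

%======================================================================
\section{Introduction and the result}
%======================================================================

Mignard and Schauenburg~\cite{MS} found inequivalent modular tensor categories (MTCs) with the same modular data $(S,T)$. Their smallest examples are separated once $(S,T)$ is supplemented by the Whitehead link~\cite{BDGRTW}, the Borromean rings~\cite{KMS}, or one of many knots~\cite{DT}. Delaney and Tran asked whether some set of framed links is a complete invariant of all MTCs~\cite[Question~5.1]{DT}. Recently Luo and Tian~\cite{LT} constructed inequivalent twisted doubles of $(\ZZ/p)^3$ that agree on every link with at most two components and are separated by a link with three. So knots are enough for the first examples, while three components are needed for the second.

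We show that the required number of components is governed by the abelian anyons. Write $\Inv(\cC)$ for the finite abelian group of isomorphism classes of invertible objects of $\cC$, and put
\begin{equation*}
r(\cC):=\min\{r\ge1:\ \Inv(\cC)\text{ is generated by $r$ elements}\}.
\end{equation*}

\begin{maintheorem}
\leavevmode
\begin{enumerate}[(A)]
\item Let $\cC,\cD$ be MTCs over $\CC$ and let $r=r(\cC)$. Suppose that a bijection $\Lambda:\Irr(\cC)\to\Irr(\cD)$ preserves the unit and the Hopf link invariants $\widetilde S$, and that
\begin{equation*}
\RT_{\cC}(L;X_1,\dots,X_r)=\RT_{\cD}(L;\Lambda X_1,\dots,\Lambda X_r)
\end{equation*}
for all framed oriented links $L\subset S^3$ with $r$ components and all $X_1,\dots,X_r\in\Irr(\cC)$. Then $\cC$ and $\cD$ are ribbon equivalent.
\item Let $r\ge1$ and fix a finite set of framed oriented links. There are Dijkgraaf--Witten categories $\cC,\cD$ with $r(\cC)=r(\cD)=r$ that are not ribbon equivalent, although under one unit-preserving bijection their invariants agree on the given links and on all links with fewer than $r$ components.
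\end{enumerate}
\end{maintheorem}

\begin{corollary}\label{cor:main}
An MTC with cyclic group of invertible objects is determined by $\widetilde S$ and its colored knot invariants. An MTC with $r(\cC)\le2$ is determined by its invariants of links with at most two components. An MTC of rank $N\ge4$ is determined by its invariants of links with at most $\log_2N$ components.
\end{corollary}

All categories of~\cite{MS} have $r=1$. Those of~\cite{LT} have $r=3$, which by the corollary is the smallest value at which such examples can occur.

We also prove an uncolored form of~(A) for pseudo-unitary MTCs, in Theorem~\ref{thm:uncolored}. Such a category is determined by its partition functions on the manifolds obtained by surgery on $r$-component links. If it has no nontrivial invertible object, it is determined by its partition functions on integral homology spheres. For the smallest examples of~\cite{MS}, a separating surgery on the figure-eight knot was found in~\cite[Proposition~3.1]{Sh}.

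Earlier complete invariants are of a different kind. An MTC can be recovered from its once-extended field theory~\cite{BDSV,Lim}, in which it is the value on the circle. Hagge and Titsworth~\cite{HT} showed that fusion categories are separated by gauge-invariant polynomials in their structure constants, and we use their method in Section~\ref{sec:reconstruction}.

\subsection{Outline}

\paragraph{\textbf{From many components to $r$ components.}}
An MTC is generated by $r$ simple objects $X_1,\dots,X_r$ (Proposition~\ref{prop:generators}). The central step is to show that links with exactly one component of each color $X_i$ determine the invariants of all links with these colors (Theorem~\ref{thm:independence}). Endomorphism algebras of tensor powers grow exponentially, whereas symmetric groups grow factorially. This forces a relation that expresses a nonzero idempotent $e$, next to one free strand, through braids that all move the free strand. A closed component passing by $e$ can therefore be spliced into the strands of $e$. Since $e^2=e$, this can be repeated for any number of components. Modularity then allows us to close up $e$ with one component of each color and with nonzero value.

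This mechanism is a braided analogue of Razmyslov's absorption of traces in the theory of polynomial identities~\cite{Ra}. Etingof and Penneys~\cite{EP} used the contrast between exponential and factorial growth in braided categories to prove rigidity. For finite gauge groups there is a classical counterpart: a finite group is a quotient of a knot group exactly when it is normally generated by one element~\cite{Jo}.

\smallskip
\paragraph{\textbf{From links to the category.}}
Links colored by the generators determine the links with arbitrary colors. These in turn give every gauge-invariant polynomial in the $F$- and $R$-symbols, and hence the category (Proposition~\ref{prop:reconstruction}).

\smallskip
\paragraph{\textbf{Sharpness.}}
As in~\cite{LT}, we compare link invariants after restriction to subgroups of a gauge group. We build a nontrivial $3$-cocycle with compatible trivializations on all subgroups that a link with fewer than $r$ components can reach.

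Section~\ref{sec:prelim} fixes conventions. Sections~\ref{sec:generators}--\ref{sec:reconstruction} contain the three steps of~(A), and Section~\ref{sec:sharp} constructs the examples for~(B). Section~\ref{sec:final} assembles the proof, and Section~\ref{sec:uncolored} treats closed three-manifolds.

%======================================================================
\section{Categorical conventions and labeled links}\label{sec:prelim}
%======================================================================

\subsection{Ribbon fusion categories}
All categories are $\CC$-linear. For a ribbon fusion category $\cB$ we write $d(X)$ for dimensions, $\theta_X$ for twists, and $\dim\cB=\sum_{X\in\Irr(\cB)}d(X)^2$. The centralizer of a fusion subcategory $\cK$ is $\cK'$, and the objects of $\cB'$ are called \emph{transparent}. We call $\cB$ \emph{positive} if all simple objects have positive dimension. These are the pseudo-unitary categories with their canonical spherical structure, and they include the unitary ones. We use the following standard facts.

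\begin{enumerate}[(F1)]
\item Simple objects have nonzero real dimensions~\cite[Theorem~2.3 and Corollary~2.10]{ENO}, and their twists are roots of unity~\cite[\S8.18]{EGNO}.
\item $\cB$ is modular if and only if $\cB'=\Vect$. In an MTC $\cC$ one has $\cK''=\cK$ for every fusion subcategory~\cite[Theorem~3.2]{Mu}. The centralizer of the pointed part $\cC_{\mathrm{pt}}$ is generated by the objects $X\otimes X^*$ with $X$ simple~\cite[\S6]{GN}.
\item Let $\cB$ be positive. If $\cB'$ is neither $\Vect$ nor $\sVect$, it contains a Tannakian subcategory $\cE\ne\Vect$. It is itself Tannakian exactly when its twist is trivial. For each Tannakian $\cE\subseteq\cB'$ there is a dominant ribbon functor $\cB\to\cB_\cE$, where $\cB_\cE$ is positive of dimension $\dim\cB/\dim\cE$, and $\cB_\cE$ is modular if $\cE=\cB'$~\cite{Bru,DGNO}.
\item A dominant tensor functor between fusion categories cannot increase the Frobenius--Perron dimension~\cite[\S6.3]{EGNO}.
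\end{enumerate}

\subsection{Markings}
Fix $n\ge1$. A \emph{labeled} link or tangle is a framed oriented one in which each component carries a label from $\{1,\dots,n\}$. An \emph{$n$-link} is a labeled link with exactly one component of each label.

\begin{definition}
A \emph{marking} $\bX=(\cB;X_1,\dots,X_n)$ is a ribbon fusion category together with objects that generate it. This means that every simple object is a summand of a tensor word in the $X_i$ and $X_i^*$. The marking is \emph{primitive} if the $X_i$ are simple and either $\cB$ is modular, or $\cB$ is positive with $\cB'\simeq\sVect$.
\end{definition}

Coloring the label $i$ by $X_i$ gives the Reshetikhin--Turaev functor $F_\bX$ on labeled tangles~\cite[Chapter~I]{Tu}. Its value on a labeled link $L$ is denoted by $J_\bX(L)$, and both are extended linearly. The function $J_\bX$ is multiplicative under split union and equals $1$ on the empty link. We will use Dedekind's lemma: distinct unital multiplicative functions from a monoid to $\CC$ are linearly independent.

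\subsection{Killing patterns}\label{subsec:killing}
A \emph{pattern} is a linear combination of labeled links in the solid torus. Patterns are multiplied by placing them in parallel. A pattern $s$ has a class $[s]$ in the complexified fusion ring $K(\cB)$, such that replacing a link component by its satellite with pattern $s$ has the effect of coloring it by $[s]$. For the annular closure of a tangle $f:u\to u$ this class is
\begin{equation*}
[s]=\sum_{Z\in\Irr(\cB)}\Tr\big(F_\bX(f)\,\big|\,\Hom(Z,F_\bX(u))\big)\,Z ,
\end{equation*}
and $[ss']=[s][s']$.

A zero-framed meridian colored by $a\in K(\cB)$ acts on a strand of simple color $Z$ by a scalar $\chi_Z(a)$. Each $\chi_Z$ is a character of $K(\cB)$, and $\chi_Z=d$ for transparent $Z$. We call $s$ a \emph{killing pattern} if $\chi_Z([s])$ is $1$ for transparent $Z$ and $0$ for all other $Z$. Encircling an object by $s$ then projects onto its transparent part. If $\cB$ is modular, the $\chi_Z$ identify $K(\cB)$ with $\CC^{\Irr(\cB)}$, and the condition on $s$ reads
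\begin{equation}\label{eq:kirby}
[s]=\frac1{\dim\cB}\sum_{Z\in\Irr(\cB)}d(Z)\,Z .
\end{equation}
This is the usual Kirby color. The next lemma says that it can be drawn using only the generators.

\begin{lemma}\label{lem:killing}
Every marking of a modular or positive category has a killing pattern.
\end{lemma}

\begin{proof}
Suppose that $\cB$ is positive. Then $d(Z)\chi_Z(X_i)$ is a sum of eigenvalues of a double braiding, with positive weights of total $d(Z)d(X_i)$. These eigenvalues are roots of unity, and the double braiding is semisimple by the balancing axiom. Hence $\chi_Z(X_i)=d(X_i)$ for all $i$ exactly when $Z$ centralizes every $X_i$, that is, when $Z$ is transparent. By interpolation, some polynomial in the $X_i$ is the class of a killing pattern.

Suppose that $\cB$ is modular, and let $\cA\subseteq K(\cB)$ be the subalgebra of classes of patterns. Partition $\Irr(\cB)$ into blocks according to $\chi_Z|_\cA$. The characters identify $\cA$ with the algebra of functions on the set of blocks, so $\dim\cA$ is the number of blocks.

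Encircling one pattern by another inside the solid torus shows that $\cA$ is stable under the operators $Z\mapsto\chi_Z(a)Z$ for $a\in\cA$. Thus $\cA$ is the direct sum of its intersections with the linear spans of the blocks. Each intersection is nonzero, because every simple object occurs in some word. By counting dimensions, each is a line. The line for the block of $\one$ is $\CC\one$, since $\one\in\cA$. So no other member of that block occurs in a word, and the block is $\{\one\}$. Its indicator function gives a killing pattern.
\end{proof}

For a word $u$ of oriented labels, let $O_s(u)$ consist of parallel zero-framed unknots labeled by $u$, all encircled by $s$. If $s$ is a killing pattern, $J_\bX(O_s(u))$ is the dimension of the transparent part of $F_\bX(u)$. In the modular case this is $\dim\Hom(\one,F_\bX(u))$.

\begin{lemma}\label{lem:common}
Let $\bX,\bY$ be markings with killing patterns $s_1,s_2$. If $J_\bX=J_\bY$ on all labeled links, then $s_1s_2$ is a killing pattern for both.
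\end{lemma}

\begin{proof}
The dimension of $[s_2]$ is the invariant of the satellite of the zero-framed unknot with pattern $s_2$. It is $1$ for $\bY$, hence also for $\bX$. So $s_1s_2$ is killing for $\bX$, and the argument is symmetric.
\end{proof}

Two strands of the same color $X$ can be isotoped so that in a small ball they form a cap below a cup, an endomorphism of $X\otimes X^*$. A \emph{band move} replaces this picture by two vertical antiparallel strands encircled by a killing pattern. It merges two distinct closed components into one, and it exchanges the terminal points of two distinct arcs.

\begin{lemma}\label{lem:band}
Let $\cB$ be modular, or positive with $\cB'\simeq\sVect$, and let $X$ be simple. The transparent part of $X\otimes X^*$ is $\one$, and a band move on strands colored $X$ multiplies the evaluation by $d(X)^{-1}$.
\end{lemma}

\begin{proof}
If the transparent fermion $f$ occurred in $X\otimes X^*$, then $f\otimes X\cong X$, contradicting $\theta_{f\otimes X}=-\theta_X$. The killing pattern therefore projects $X\otimes X^*$ onto $\one$. This projection is $d(X)^{-1}$ times the cap followed by the cup.
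\end{proof}

%======================================================================
\section{Generators of a modular category}\label{sec:generators}
%======================================================================

A nontrivial finite group is normally generated by as many elements as are needed to generate its abelianization, and by one element if it is perfect~\cite{Ku}. We need the analogue for MTCs. Simple generators of fusion categories, in particular nilpotent ones, are studied in~\cite{Na,Ge}.

\begin{proposition}\label{prop:generators}
Every MTC $\cC$ is generated by $r(\cC)$ simple objects.
\end{proposition}

\begin{proof}
A minimal nontrivial fusion subcategory is either pointed or has no nontrivial invertible object. Let $\cK_1,\dots,\cK_t$ be those of the second kind, and let $\cL_j$ be generated by $\cC_{\mathrm{pt}},\cK_1,\dots,\cK_j$. We show by induction that the simple objects of $\cL_j$ are the products $g\otimes Z_1\otimes\dots\otimes Z_j$ with $g$ invertible and $Z_i\in\Irr(\cK_i)$, and that $\cL_j\cap\cK_{j+1}=\Vect$.

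Assume the first statement for $j$, and let $W\ne\one$ be a simple object of $\cL_j\cap\cK_{j+1}$. It is not invertible, so one of its factors $Z_i$ is not invertible. Then $Z_i\otimes Z_i^*\subseteq W\otimes W^*$ gives a nontrivial simple object in $\cK_i\cap\cK_{j+1}$, contrary to minimality. Thus the intersection is trivial. For simple $W\in\cL_j$ and $Z\in\cK_{j+1}$ we get $\End(W\otimes Z)\cong\Hom(W^*\otimes W,Z\otimes Z^*)=\CC$, which proves the first statement for $j+1$.

Since $\cK_j\not\subseteq\cL_{j-1}=\cL_{j-1}''$, there is a simple object $Y_j$ that centralizes $\cL_{j-1}$ but not $\cK_j$.

Double braiding with a simple object $X$ defines a character of $\Inv(\cC)$, the \emph{degree} of $X$. The degrees form a subgroup of the character group, whose annihilator is trivial by modularity. So every character is a degree, and we can choose simple objects $X_1,\dots,X_r$, with $r=r(\cC)$, whose degrees generate the character group.

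For $j=1,\dots,t$ in turn, if $X_1$ centralizes $\cK_j$, replace it by a simple summand $X$ of $X_1\otimes Y_j$. The degree does not change. The object $X$ does not centralize $\cK_j$, because $Y_j\subseteq X_1^*\otimes X$. It does not centralize $\cK_i$ for $i<j$, because $X_1\subseteq X\otimes Y_j^*$ does not. At the end, the centralizer of $X_1,\dots,X_r$ contains no $\cK_j$ and no nontrivial invertible object. It is therefore trivial, and the $X_i$ generate $\cC$ by~(F2).
\end{proof}

%======================================================================
\section{Absorption of closed components}\label{sec:absorption}
%======================================================================

Throughout this section $\bX^1,\dots,\bX^t$ are primitive markings with $n$ labels, and $\lambda_1,\dots,\lambda_t\in\CC^\times$. Let $w(L)$ be the sum of all entries of the linking matrix of $L$. Equivalently, it is the sum of the crossing signs in a diagram with blackboard framing. Put
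\begin{equation}\label{eq:hat}
J_j(L):=\lambda_j^{w(L)}J_{\bX^j}(L),\qquad
\delta_{j,i}:=\frac{\prod_{l=1}^nd(X^j_l)^2}{d(X^j_i)},\qquad
\widehat J_j(L):=\delta_j(L)J_j(L),
\end{equation}
where $\delta_j(L)$ is the product of one factor $\delta_{j,i}$ for each closed component of label $i$. The scalars $\lambda_j$ are needed only for homology spheres, and are equal to $1$ elsewhere.

\begin{theorem}[Linear independence]\label{thm:independence}
If the functions $\widehat J_1,\dots,\widehat J_t$ on the set of all labeled links are pairwise distinct, then the restrictions of $J_1,\dots,J_t$ to $n$-links are linearly independent.
\end{theorem}

\subsection{A braided trace identity}
A \emph{bundle} is a row of $2n$ parallel strands $(1,\uparrow),(1,\downarrow),\dots,(n,\uparrow),(n,\downarrow)$. In the $j$-th marking it represents the self-dual object
\begin{equation*}
A_j=\bigotimes_{i=1}^nX^j_i\otimes(X^j_i)^*.
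\end{equation*}
Replacing each strand of a braid by a bundle defines an algebra homomorphism
\begin{equation*}
\CC[\Br_m]\longrightarrow\prod_{j=1}^t\End(A_j^{\otimes m}).
\end{equation*}
Let $R_m$ be its image. We embed $\Br_m$ in $\Br_{m+1}$ by adding a straight strand on the right.

\begin{lemma}\label{lem:trace}
There are $m\ge1$, $e\in\CC[\Br_m]$ and $h\in\CC[\Br_{m+1}]$ such that
\begin{enumerate}[(i)]
\item the image of $e$ in $R_m$ is a nonzero idempotent;
\item $h$ is a linear combination of braids whose permutations do not fix $m+1$;
\item $e$ and $h$ have the same image in $R_{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak r_m\subset\CC[\Br_m]$ be the preimage of the radical of $R_m$, and let $c_m\ge1$ be its codimension. Since the categories are fusion, $c_m$ grows at most exponentially. Hence $c_{m+1}<(m+1)c_m$ for some $m\ge1$, which we fix.

Put $G=\Br_{m+1}$, and let $H\le G$ consist of the braids whose permutations fix $m+1$. Let $\beta_1=1,\beta_2,\dots,\beta_{m+1}$ represent $G/H$, and let $\pi:\CC[G]\to\CC[H]$ delete the terms outside $H$. This is a map of $\CC[H]$-bimodules, so it sends ideals to ideals. Let $\mathfrak k$ be the kernel of $\CC[G]\to R_{m+1}$. The ideal $\pi(\mathfrak k)$ contains $\mathfrak k\cap\CC[H]$, so it has finite codimension.

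We first show that
\begin{equation}\label{eq:nilpotent}
\pi(\mathfrak r_{m+1})^N\subseteq\pi(\mathfrak k)\qquad\text{for some }N\ge1.
\end{equation}
Let $U$ be a simple module over $\CC[H]/\pi(\mathfrak k)$. An element $y\in\CC[G]$ acts on $\operatorname{Ind}_H^GU=\bigoplus_i\beta_i\otimes U$ by the matrix with entries $\pi(\beta_i^{-1}y\beta_l)$. So the induced module is an $R_{m+1}$-module. By Clifford's theorem its restriction to the pure braid group is semisimple. That subgroup is normal of finite index, so averaging shows that the induced module is semisimple over $G$. It is therefore annihilated by $\mathfrak r_{m+1}$, and $U$ is annihilated by $\pi(\mathfrak r_{m+1})$. Thus $\pi(\mathfrak r_{m+1})$ maps into the radical of the finite-dimensional algebra $\CC[H]/\pi(\mathfrak k)$, which proves~\eqref{eq:nilpotent}.

Now choose a linear complement $W$ of $\mathfrak r_m$ in $\CC[\Br_m]$. By the choice of $m$ there are $x_1,\dots,x_{m+1}\in W$, not all zero, with $y=\sum_i\beta_ix_i\in\mathfrak r_{m+1}$. Each $x_i=\pi(\beta_i^{-1}y)$ lies in the ideal
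\begin{equation*}
\mathfrak a:=\pi(\mathfrak r_{m+1})\cap\CC[\Br_m]
\end{equation*}
of $\CC[\Br_m]$. So the image of $\mathfrak a$ in $R_m$ is an ideal not contained in the radical, and it contains a nonzero idempotent. Lift this idempotent to $x\in\mathfrak a$ and put $e=x^N$. Then (i) holds. By~\eqref{eq:nilpotent} we have $e=\pi(z)$ for some $z\in\mathfrak k$, and $h=e-z$ satisfies (ii) and~(iii).
\end{proof}

\subsection{Frames}
Fix $m,e,h$ as in Lemma~\ref{lem:trace}. A \emph{frame} is a labeled tangle $Q$ in the complement of a box, whose endpoints match $m$ bundles at the bottom of the box and $m$ bundles at the top. It may have closed components. For $x\in\CC[\Br_m]$, inserting the bundled braids of $x$ into the box gives a combination $Q[x]$ of labeled links.

A crossing of two bundles contributes zero to $w$. Hence $w(Q[b])$ is independent of the braid $b$, and $J_j(Q[x])$ depends only on the image of $x$ in $R_m$. The same holds for boxes with $m+1$ bundles.

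A frame is \emph{cyclic} if there is an $m$-cycle $\rho$ such that, for each label $i$ and each $k$, its arcs make the following connections.
\begin{itemize}
\item At the bottom, $(i,\downarrow)$ of bundle $k$ is joined to $(i,\uparrow)$ of bundle $k$.
\item At the top, $(i,\uparrow)$ of bundle $k$ is joined to $(i,\downarrow)$ of bundle $\rho(k)$.
\end{itemize}
For every braid $b$, the strands of label $i$ in the box then lie on a single component of $Q[b]$. Indeed, a strand entering the top at $(i,\downarrow)$ of some bundle returns to $(i,\uparrow)$ of the same bundle, and continues to the next bundle in the cycle. So if a cyclic frame $Q$ has no closed components, $Q[e]$ is a combination of $n$-links.

\begin{lemma}\label{lem:absorb}
For every cyclic frame $Q$ there is a linear combination $\Theta$ of $n$-links such that
\begin{equation*}
J_j(\Theta)=\delta_j(Q)\,J_j(Q[e])\qquad\text{for all }j=1,\dots,t.
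\end{equation*}
\end{lemma}

\begin{proof}
We use induction on the number of closed components of $Q$. If there are none, take $\Theta=Q[e]$. Otherwise let $C$ be a closed component, with label $i$.

Replace $e$ by $e^2$, drawn as a lower and an upper box. Isotope a short arc of $C$ so that it runs upward just to the right of the upper box. Complete this arc to a bundle, in which it is the strand $(i,\uparrow)$, using arcs of $2n-1$ new split zero-framed unknots. This multiplies $J_j$ by $\delta_{j,i}$. The upper box together with the new bundle displays $e\in\CC[\Br_{m+1}]$, which we may replace by $h=\sum_bh_b\,b$.

Consider one braid $b$ in this sum, with permutation $\sigma$. Outside the enlarged upper box, the top of each strand of bundle $m+1$ is joined to its own bottom. Since $\sigma(m+1)\ne m+1$, the bundle entering at $\sigma^{-1}(m+1)$ leaves at $m+1$, travels along these $2n$ arcs, enters again at $m+1$, and leaves at $\sigma(m+1)$. So $C$ and the new unknots have become parts of arcs ending on the lower box, and the $m$ bundles are permuted as whole bundles.

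Everything outside the lower box is therefore a cyclic frame $Q_b$, with a cycle conjugate to $\rho$. Its closed components are those of $Q$ other than $C$. We obtain
\begin{equation*}
\delta_j(Q)J_j(Q[e])=\sum_bh_b\,\delta_j(Q_b)J_j(Q_b[e]),
\end{equation*}
with coefficients $h_b$ independent of $j$, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{lem:nonzero}
If $e$ has nonzero image in $\End(A_j^{\otimes m})$, there is a cyclic frame $Q$ with $J_j(Q[e])\ne0$.
\end{lemma}

\begin{proof}
Since $w(Q[b])$ does not depend on $b$, we may assume $\lambda_j=1$. Let $W\ne0$ be the summand of $A_j^{\otimes m}$ cut out by $e$. Take the annular closure of $e$ alongside $m$ further straight bundles, and encircle all of it by a killing pattern for $\bX^j$. The value is the dimension of the transparent part of $W\otimes A_j^{\otimes m}$. This part contains $\one$ because $A_j$ is self-dual, and all transparent simple objects have dimension $1$. So the value is positive. Expanding the pattern, we find a frame $Q$ with $J_j(Q[e])\ne0$.

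For each label, the arcs of $Q$ define a bijection from the points where strands leave the box to the points where they enter it. A band move between two arcs changes this bijection by a transposition. By Lemma~\ref{lem:band} the value stays nonzero, so it is nonzero on some term of the new killing pattern. Finitely many such moves produce any prescribed bijections, in particular those of a cyclic frame.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Suppose that a nontrivial combination $\sum_ja_jJ_j$ vanishes on $n$-links. Discard the markings with $a_j=0$, and choose $m,e,h$ for the remaining ones. The image of $e$ is nonzero for some $j$, say $j=1$. Choose $Q$ by Lemma~\ref{lem:nonzero}. For every labeled link $L$ the split union $Q\sqcup L$ is a cyclic frame, so Lemma~\ref{lem:absorb} gives
\begin{equation*}
\sum_ja_j\,\delta_j(Q)\,J_j(Q[e])\,\widehat J_j(L)=0 .
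\end{equation*}
The $\widehat J_j$ are distinct and multiplicative, and the coefficient of $\widehat J_1$ is nonzero. This contradicts Dedekind's lemma.
\end{proof}

%======================================================================
\section{Recovering the category from labeled links}\label{sec:reconstruction}
%======================================================================

In this section links may have any number of components, and the objects of a marking need not be simple.

\begin{proposition}\label{prop:reconstruction}
Let $\bX$ and $\bY$ be markings of MTCs $\cC$ and $\cD$. If $J_\bX=J_\bY$ on all labeled links, there is a ribbon equivalence $\cC\to\cD$ taking each $X_i$ to an object isomorphic to $Y_i$.
\end{proposition}

This follows from the next two lemmas.

\subsection{Matching the simple objects}

\begin{lemma}\label{lem:matching}
Under the hypothesis of Proposition~\ref{prop:reconstruction}, some bijection $\Irr(\cC)\to\Irr(\cD)$ preserves the unit and all colored link invariants, and takes the class of $X_i$ to that of $Y_i$.
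\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:killing} and~\ref{lem:common} there is a common killing pattern $s$. Let $N=|\Irr(\cC)|$ and introduce $N$ new labels. For $Z=(Z_1,\dots,Z_N)\in\Irr(\cC)^N$ and a link $L$ with old and new labels, color the old labels by the $X_i$ and the new ones by the $Z_k$. Let $\psi_Z(L)$ be the resulting invariant divided by $d(Z_k)$ for each component with new label $k$. Then $\psi_Z$ is multiplicative.

Adding a split zero-framed unknot with a new label does not change $\psi_Z$, so we may assume that all new labels occur in $L$. For each new label, merge its components into one by band moves, and replace that component by its satellite with pattern $s$. The result $L^\sharp$ has only old labels. By Lemma~\ref{lem:band} and~\eqref{eq:kirby},
\begin{equation*}
J_\bX(L^\sharp)=\sum_{Z\in\Irr(\cC)^N}\Big(\prod_{k=1}^N\frac{d(Z_k)^2}{\dim\cC}\Big)\psi_Z(L).
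\end{equation*}
The same formula, with the same $L^\sharp$, holds for $\bY$. All weights are positive by~(F1). By Dedekind's lemma, each $\psi_Z$ equals $\psi_{Z'}$ for some $Z'\in\Irr(\cD)^N$.

Apply this to an enumeration $Z$ of $\Irr(\cC)$. Evaluating on $O_s(k,l^*)$, for new labels $k,l$, gives
\begin{equation*}
\frac{\dim\Hom(Z_l,Z_k)}{d(Z_k)d(Z_l)}=\frac{\dim\Hom(Z'_l,Z'_k)}{d(Z'_k)d(Z'_l)} .
\end{equation*}
So the $Z'_k$ are distinct and $d(Z'_k)=\pm d(Z_k)$. By symmetry the two categories have the same rank, and $Z_k\mapsto Z'_k$ is a bijection. For a word $u$ in the old labels, evaluating on $O_s(u,k^*)$ gives
\begin{equation*}
\frac{\dim\Hom(Z_k,F_\bX(u))}{d(Z_k)}=\frac{\dim\Hom(Z'_k,F_\bY(u))}{d(Z'_k)} .
\end{equation*}
The left side is nonzero for some $u$, so $d(Z'_k)=d(Z_k)$. Hence the unnormalized link invariants agree, and so do the multiplicities in every word. The empty word and the words of length one give the remaining assertions.
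\end{proof}

\subsection{Gauge invariants as link invariants}

\begin{lemma}\label{lem:gauge}
A bijection between the simple objects of two MTCs that preserves the unit and all colored link invariants is induced by a ribbon equivalence.
\end{lemma}

\begin{proof}
Identify the two sets of simple objects. The dimensions, twists and $\widetilde S$ agree, and hence so do the fusion coefficients $N_{ab}^c$. In each category identify $\Hom(c,a\otimes b)$ with a fixed space $V_{ab}^c$ of dimension $N_{ab}^c$, and identify $\Hom(a\otimes b,c)$ with its dual by composition. The associator, the braiding and their inverses become tensors $F^{\pm1},R^{\pm1}$ on these spaces. They give a point of the affine variety $\mathcal V$ defined by the pentagon and hexagon equations together with $FF^{-1}=1$ and $RR^{-1}=1$. The reductive group $\mathcal G=\prod GL(V_{ab}^c)$ acts on $\mathcal V$. It suffices to show that our two points lie in one orbit. This gives a braided equivalence fixing the labels, which preserves the twists.

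All orbits are closed, by the dimension argument of~\cite[\S3]{HT}, which we recall. A point of $\mathcal V$ is a semisimple braided monoidal category with the given fusion rules. It has a unit in the sense of~\cite[\S2.1]{EGNO}. It is also rigid, since by~\cite[Corollary~1.3]{EP} a finite semisimple braided category is rigid whenever $N_{ab}^{\one}=\delta_{a,b^*}$ for a bijection $*$ of the labels. The stabilizer of the point consists of tensor structures on the identity functor. These fall into finitely many isomorphism classes by Ocneanu rigidity~\cite[Theorem~2.31]{ENO}. The trivial class is the subgroup of scalars $(t_at_b/t_c)$ with $t_a\in\CC^\times$, which does not depend on the point. So all orbits have the same dimension, and are therefore closed.

Distinct closed orbits are separated by invariant polynomials. By the first fundamental theorem for general linear groups~\cite{Pr}, these are spanned by the complete contractions of copies of $F^{\pm1}$ and $R^{\pm1}$, taken at fixed labels. It remains to express such a contraction through link invariants.

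Each entry of $F^{\pm1}$ or $R^{\pm1}$ is an inverse dimension times the value of a closed trivalent ribbon graph. The vertices of this graph carry basis vectors $v_\mu:c\to a\otimes b$ or dual basis vectors $v^\mu:a\otimes b\to c$. Up to these dimensions, a complete contraction is the value of a split union of such graphs, with the vertices grouped into pairs $(v_\mu,v^\mu)$ and summed over $\mu$ in each pair. Bend the leg $c$ to obtain
\begin{equation*}
\tilde v_\mu:\one\to a\otimes b\otimes c^*,\qquad \tilde v^\mu:a\otimes b\otimes c^*\to\one,\qquad \tilde v^\mu\tilde v_\nu=d(c)\delta_{\mu\nu}.
\end{equation*}
Then $\sum_\mu\tilde v_\mu\tilde v^\mu$ is $d(c)$ times the projection of $a\otimes b\otimes c^*$ onto its $\one$-isotypic part. Move the two vertices of a pair next to each other by an isotopy. We may then replace them by $d(c)$ times three strands encircled by the Kirby color~\eqref{eq:kirby}. Doing this for all pairs leaves a linear combination of colored links. The links depend only on the contraction, and the coefficients only on the dimensions. So the contraction has the same value in both categories.
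\end{proof}

%======================================================================
\section{Categories that require \texorpdfstring{$r$}{r} components}\label{sec:sharp}
%======================================================================

Fix $r\ge1$ and $k\ge3$.

\begin{theorem}[Sharpness]\label{thm:sharp}
There are a finite group $G$ and a $3$-cocycle $\omega$ such that $\cC=\cZ(\Vect_G)$ and $\cD=\cZ(\Vect_G^\omega)$, with their positive ribbon structures, have the following properties.
\begin{enumerate}[(i)]
\item $\Inv(\cC)\cong\Inv(\cD)\cong(\ZZ/3)^r$.
\item $\cC$ and $\cD$ are not ribbon equivalent.
\item One unit-preserving bijection of simple objects preserves the invariants of all framed oriented links that have fewer than $r$ components or are closures of braids on at most $k$ strands.
\end{enumerate}
\end{theorem}

\subsection{The group and the cocycle}
Let $P=(\ZZ/3)^r$, $\FF=\FF_7$ and $t>3^rk$. Choose one character from each pair $\{\chi,\chi^{-1}\}$ of nontrivial characters $P\to\FF^\times$. Let $E$ be the sum of $t$ copies of each chosen character, and put $\Gamma=E\rtimes P$. No chosen character, and no product of two of them, is trivial. Hence
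\begin{equation}\label{eq:H12}
H^1(\Gamma,\FF)=(E^*)^P=0,\qquad H^2(\Gamma,\FF)=(\Lambda^2E^*\oplus E^*)^P=0 .
\end{equation}
Call a subgroup of $\Gamma$ \emph{small} if it does not contain $E$.

\begin{lemma}\label{lem:small}
A subgroup $K\le\Gamma$ is small if it is generated by $k$ elements, or if it is the normal closure in $K$ of fewer than $r$ elements.
\end{lemma}

\begin{proof}
Suppose that $K=E\rtimes P_1$ with $P_1\le P$. In the first case, Schreier's bound shows that $E$ is generated by $3^rk<t$ elements, which is false. In the second case $K^{\mathrm{ab}}$ is generated by fewer than $r$ elements, so $P_1\ne P$. Some chosen character is then trivial on $P_1$, and $K^{\mathrm{ab}}$ surjects onto $\FF^t$. This is impossible since $t>r$.
\end{proof}

Let $\Omega$ be the disjoint union of the sets $\Gamma/K$ over all small $K$, and let $I$ be the kernel of the augmentation $\FF[\Omega]\to\FF$. Fix $x_0\in\Omega$. Then $\xi(g)=gx_0-x_0$ is a $1$-cocycle with values in $I$. Put
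\begin{equation*}
V:=(I\otimes I)/(I\otimes I)^\Gamma,
\end{equation*}
and let $\gamma\in Z^2(\Gamma,V)$ be the image of $\xi\cup\xi$.

\begin{lemma}\label{lem:gamma}
$V^\Gamma=0$ and $[\gamma]\ne0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:H12}, $V^\Gamma=0$ and $H^2(\Gamma,I\otimes I)\to H^2(\Gamma,V)$ is injective. It suffices to show that $\xi\cup\xi$ has nonzero class on $E$.

Let $a\in H^*(E,\FF)$ be the product of the Bocksteins of all nonzero linear forms on $E$. It is a nonzero element of a polynomial subring, so $a^2\ne0$, and it restricts to zero on every proper subgroup. All stabilizers of $E$ on $\Omega$ are proper. By Shapiro's lemma, $a$ maps to zero in $H^*(E,\FF[\Omega])$. So it is in the image of the connecting map of $0\to\FF\to\FF[\Omega]\to I^*\to0$. This means that $a=\langle\xi\cup b\rangle$ for a class $b$ with coefficients in $I^*$, where the brackets denote evaluation. Up to sign, $a^2$ is then a contraction of $\xi\cup\xi\cup b\cup b$. Hence $[\xi\cup\xi]\ne0$.
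\end{proof}

Put $G_1=V^*\rtimes\Gamma$, and let $\nu:G_1\to V^*$ be the $1$-cocycle $(v,g)\mapsto v$. With $\zeta=e^{2\pi i/7}$, define the normalized $3$-cocycle
\begin{equation*}
\omega:=\zeta^{\langle\gamma\cup\nu\rangle}\in Z^3(G_1,\CC^\times).
\end{equation*}

\begin{lemma}\label{lem:omega}
$[\omega]\ne0$.
\end{lemma}

\begin{proof}
Use the Lyndon--Hochschild--Serre spectral sequence of $V^*\to G_1\to\Gamma$ with coefficients in $\CC^\times$. Since $\nu$ restricts to the identity of $V^*$, the class $[\omega]$ has filtration at least two and is represented by $\pm[\gamma]$ in $E_2^{2,1}=H^2(\Gamma,V)$. The only differential into this term is $d_2:H^2(V^*,\CC^\times)^\Gamma\to H^2(\Gamma,V)$. The automorphism $(v,g)\mapsto(-v,g)$ acts trivially on the source, which consists of alternating bicharacters. It acts by $-1$ on the target, which has odd order. So $d_2=0$, and $[\gamma]\ne0$ gives the claim.
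\end{proof}

Finally, let $U$ be the augmentation ideal of $\FF_2[G_1]$, and put $G=U\rtimes G_1$. Since $|G_1|$ is odd, the faithful module $U$ has no invariants and no coinvariants. So $G$ has trivial center. The coinvariants of $V^*$ and $E$ vanish as well, so $G^{\mathrm{ab}}=P$. Inflate $\omega$ to $G$. Its class remains nonzero because $G_1$ is a retract of $G$.

\subsection{Compatible trivializations}
Let $\cF$ be the family of subgroups of $G$ whose image in $\Gamma$ is small. It is closed under taking subgroups, and by Lemma~\ref{lem:small} any three elements of $G$ lie in one of its members.

Each $H\in\cF$ fixes a point $x_H\in\Omega$. With $y_H=x_0-x_H\in I$ we have $\partial y_H=\xi|_H$. Hence
\begin{equation*}
\beta_H:=\zeta^{\langle y_H\cup\xi\cup\nu\rangle}\qquad\text{satisfies}\qquad\partial\beta_H=\omega|_H .
\end{equation*}
For $K\le H$ the vector $y_H-y_K$ is $K$-invariant. On $K$ we therefore have
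\begin{equation}\label{eq:coherent}
(y_H-y_K)\cup\xi\cup\nu=\partial\big((y_H-y_K)\cup y_H\cup\nu\big),
\end{equation}
so $\beta_H|_K/\beta_K$ is a coboundary.

The conjugation groupoid of a group $H$ has objects $a\in H$ and arrows $g:a\to gag^{-1}$. Objects of $\cZ(\Vect_H^\omega)$ are projective representations of this groupoid. Their multiplier $\tau$ is the transgression of $\omega$, and is compatible with restriction to subgroups~\cite{Wi}. For an object $X$ of $\cC$ or $\cD$, let $X|_H$ be the part of $X$ graded by $H$, with the half-braiding restricted to $H$.

For $H\in\cF$, the cochain $\beta_H$ gives a ribbon equivalence $\Phi_H:\cZ(\Vect_H)\to\cZ(\Vect_H^\omega)$. It keeps the underlying graded space and multiplies the action of each arrow by
\begin{equation*}
\epsilon_H(g:a\to gag^{-1})=\big(\beta_H(g,a)/\beta_H(gag^{-1},g)\big)^{\pm1},
\end{equation*}
with a sign fixed by the conventions. In particular $\partial\epsilon_H=\tau|_H$.

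\begin{lemma}\label{lem:bijection}
There is a unit-preserving bijection $\Lambda:\Irr(\cC)\to\Irr(\cD)$ with $(\Lambda X)|_H\cong\Phi_H(X|_H)$ for all $X$ and all $H\in\cF$.
\end{lemma}

\begin{proof}
Changing $\beta_H$ by a coboundary does not change $\epsilon_H$ on a loop $b:a\to a$. By~\eqref{eq:coherent} with $K=\langle a,b\rangle$, the value $\epsilon_H(b:a\to a)$ is independent of $H$. Since any three elements lie in a member of $\cF$, these values trivialize $\tau$ on the centralizer of $a$.

Choose a representative $a_0$ of each conjugacy class. A connected groupoid is equivalent to any of its automorphism groups. So the trivializations at the $a_0$ extend to a $1$-cochain $\epsilon$ on the conjugation groupoid of $G$ with $\partial\epsilon=\tau$. Let $\Lambda$ multiply the action of every arrow by $\epsilon$. It preserves the unit because the $\beta_H$ are normalized.

For $H\in\cF$ the ratio $\epsilon/\epsilon_H$ is a $1$-cocycle on the conjugation groupoid of $H$. Its value on a loop $b:a\to a$ is independent of $H$, so we may compute it in $\langle a,b,g\rangle\in\cF$, where $gag^{-1}=a_0$. There it equals the value on the conjugate loop at $a_0$, which is $1$. A $1$-cocycle that is trivial on all loops is a coboundary, and this gives the required isomorphism.
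\end{proof}

\subsection{Comparison of the two categories}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) An invertible object has a one-dimensional underlying space, so its flux is central and hence trivial. Both groups are therefore $\Hom(G,\CC^\times)\cong P$.

(ii) By~\cite[\S11]{TV}, the partition function of $\cD$ on a closed connected oriented three-manifold $M$ is the state sum of $\Vect_G^\omega$. This is the Dijkgraaf--Witten sum~\cite{DW}
\begin{equation*}
\frac1{|G|}\sum_{\varphi:\pi_1M\to G}\langle\varphi^*\omega,[M]\rangle .
\end{equation*}
For $\cC$ every term is replaced by $1$. Every class in $H_3(G,\ZZ)$ is represented by such a pair $(M,\varphi)$. Since $[\omega]\ne0$, for some $M$ one of the terms is a root of unity other than $1$. The two partition functions then have different real parts.

(iii) Let $L$ be the closure of a braid on $q$ strands, at first with blackboard framing. Its invariant is the linear trace of the braid operator on the tensor product of the colors. This space is graded by tuples $(a_1,\dots,a_q)\in G^q$, and the braid operator preserves the subgroup that a tuple generates.

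The trace over the tuples in $H^q$ is the invariant of $L$ with the restricted colors $X|_H$. For $H\in\cF$ it is the same in $\cC$ and $\cD$, by Lemma~\ref{lem:bijection}. By induction on $|H|$, the traces over the tuples that generate exactly $H$ also agree for $H\in\cF$.

Only tuples fixed by the braid contribute to the trace. Such a tuple defines a homomorphism from the link group to $G$. Its image is generated by $q$ elements, and is normally generated by one meridian for each component. Under either hypothesis in~(iii), Lemma~\ref{lem:small} puts this image in $\cF$. So the invariants agree. The case $q\le2$ shows that dimensions and twists agree, which extends the equality to all framings.
\end{proof}

%======================================================================
\section{Completion of the proof}\label{sec:final}
%======================================================================

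We first record a version of~(A) that involves only one tuple of colors.

\begin{theorem}\label{thm:marked}
Let $\cC$ and $\cD$ be MTCs generated by simple objects $X_1,\dots,X_n$ and $Y_1,\dots,Y_n$, with $d(X_i)=d(Y_i)$. If
\begin{equation*}
\RT_\cC(L;X_1,\dots,X_n)=\RT_\cD(L;Y_1,\dots,Y_n)
\end{equation*}
for all framed oriented $n$-component links $L$, then some ribbon equivalence $\cC\to\cD$ takes each $X_i$ to $Y_i$.
\end{theorem}

\begin{proof}
The two markings are primitive, and their invariants are linearly dependent on $n$-links. By Theorem~\ref{thm:independence}, $\widehat J_\bX=\widehat J_\bY$. The factors $\delta$ in~\eqref{eq:hat} agree, so $J_\bX=J_\bY$ on all labeled links. Now apply Proposition~\ref{prop:reconstruction}.
\end{proof}

For $n=1$ this says that the framed knot invariant of a single generating anyon determines the MTC together with that anyon.

\begin{proof}[Proof of the Main Theorem]
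For~(A), choose simple generators $X_1,\dots,X_r$ of $\cC$ by Proposition~\ref{prop:generators}. Since $\Lambda$ preserves $\widetilde S$ and the unit, it preserves dimensions and, by the Verlinde formula, fusion rules. So the $\Lambda X_i$ generate $\cD$, and Theorem~\ref{thm:marked} applies. For~(B), use Theorem~\ref{thm:sharp} with $k$ at least the braid index of each given link.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first two statements are the cases $r\le2$ of~(A). For the third, either $r(\cC)=1$ or $2^{r(\cC)}\le|\Inv(\cC)|\le N$. The Hopf link is included because $\log_2N\ge2$.
\end{proof}

\begin{remark}
The equivalence in~(A) agrees with $\Lambda$ on the chosen generators. We do not claim that it agrees with $\Lambda$ on all simple objects. There are only finitely many MTCs with given fusion rules~\cite[Theorem~2.31 and Remark~2.33]{ENO}, so for a given $\cC$ finitely many $r$-component links suffice in~(A). By~(B), this finite set must depend on $\cC$, even when $r=1$.
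\end{remark}

%======================================================================
\section{Uncolored partition functions and homology spheres}\label{sec:uncolored}
%======================================================================

For a positive MTC put $D=\sqrt{\dim\cC}>0$ and $\Delta_\pm=\sum_Xd(X)^2\theta_X^{\pm1}$, so that $\Delta_+\Delta_-=D^2$. Let $M_L$ be obtained by surgery on a framed $n$-component link $L$ of signature $\sigma(L)$. Its partition function is~\cite[Chapter~II, \S2.2]{Tu}
\begin{equation}\label{eq:surgery}
Z_\cC(M_L)=\Big(\frac{\Delta_-}{D}\Big)^{\sigma(L)}D^{-n-1}\langle L\rangle_\cC,\qquad
\langle L\rangle_\cC=\sum_{X\in\Irr(\cC)^n}\Big(\prod_id(X_i)\Big)\RT_\cC(L;X).
\end{equation}

\begin{theorem}\label{thm:uncolored}
Let $\cC$ and $\cD$ be positive MTCs. They are ribbon equivalent under either of the following hypotheses.
\begin{enumerate}[(i)]
\item $Z_\cC(M_L)=Z_\cD(M_L)$ for all framed links $L$ with $r(\cC)$ components.
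\item $\Inv(\cC)$ is trivial, and $Z_\cC(M)=Z_\cD(M)$ for every integral homology sphere $M$ obtained by $+1$ surgery on a knot.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:sharp} and~\eqref{eq:surgery}, the number of components in~(i) cannot be lowered for any value of $r$.

\subsection{Expansion into primitive terms}

\begin{lemma}\label{lem:expand}
Let $X_1,\dots,X_n$ be simple objects of a positive category $\cB$. On $n$-links, $\RT_\cB(\,\cdot\,;X_1,\dots,X_n)$ is a finite sum of functions $J_\bY$. Here each $\bY=(\cB_1;Y_1,\dots,Y_n)$ is a primitive marking of a positive category, $\theta_{Y_i}=\theta_{X_i}$, and either $\cB_1=\cB$ or $\dim\cB_1<\dim\cB$.
\end{lemma}

\begin{proof}
Pass to the subcategory generated by the $X_i$. If the resulting marking is primitive, take it as the only term. Otherwise (F3) gives a ribbon functor to a positive category of at most half the dimension. Decompose the images of the $X_i$ into simple objects. The invariant of an $n$-link is additive in each color, so we may repeat the argument for each tuple of summands. The process ends because dimensions are at least~$1$.
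\end{proof}

\begin{lemma}\label{lem:compare}
Let $\bX$ and $\bY$ be markings of positive categories $\cC$ and $\cB$.
\begin{enumerate}[(i)]
\item If both are primitive and $\widehat J_\bX=\widehat J_\bY$, then $J_\bX=J_\bY$.
\item If $\cC$ is modular and $J_\bX=J_\bY$, there is a dominant ribbon functor $\cB\to\cC$. It is an equivalence if $\bY$ is primitive.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $J_\bY=J_\bX\circ\kappa$, where $\kappa$ multiplies a labeled link by a constant $t_i>0$ for each component of label $i$. Let $s_1,s_2$ be killing patterns for $\bX,\bY$, and put $s=\kappa^{-1}(s_1)s_2$. As in Lemma~\ref{lem:common}, $s$ is killing for $\bY$ and $\kappa(s)$ is killing for $\bX$. By Lemma~\ref{lem:band},
\begin{equation*}
1=J_\bY\big(O_s(i,i^*)\big)=t_i^2\,J_\bX\big(O_{\kappa(s)}(i,i^*)\big)=t_i^2 .
\end{equation*}
So every $t_i$ is $1$.

(ii) Let $s$ be a common killing pattern. Inserting a full ribbon twist on the strands $u$ of $O_s(u)$ does not change its value in $\cC$, and hence does not change it in $\cB$. If $N_Z$ is the multiplicity of $Z$ in $F_\bY(u)$, this says
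\begin{equation*}
\sum_{Z\in\Irr(\cB')}N_Z\,d(Z)\,\theta_Z=\sum_{Z\in\Irr(\cB')}N_Z\,d(Z).
\end{equation*}
By positivity, $\theta_Z=1$ for all transparent $Z$, so $\cB'$ is Tannakian. By~(F3) there is a dominant ribbon functor from $\cB$ to the MTC $\cB_{\cB'}$. The images of the $Y_i$ form a marking of it with invariant $J_\bX$, so $\cB_{\cB'}\simeq\cC$ by Proposition~\ref{prop:reconstruction}. If $\bY$ is primitive, then $\cB'=\Vect$.
\end{proof}

\subsection{Surgery on links}

\begin{proof}[Proof of Theorem~\ref{thm:uncolored}\textup{(i)}]
Put $n=r(\cC)$, and let $N>0$ be a common multiple of the orders of all twists in both categories. The unlinks with framings $(1,1,\dots,1)$ and $(N,1,\dots,1)$ have partition functions $D^{-1}$ and $\Delta_-/D$. So these two numbers agree for $\cC$ and $\cD$. By~\eqref{eq:surgery}, $\langle L\rangle_\cC=\langle L\rangle_\cD$ for all $n$-links $L$.

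Expand both sides by Lemma~\ref{lem:expand}. All coefficients are positive. By Proposition~\ref{prop:generators}, one term on the left is a marking $\bX$ of $\cC$ itself. Collect the terms that have the same invariant on all labeled links. By Lemma~\ref{lem:compare}(i) and Theorem~\ref{thm:independence}, the collected terms are linearly independent on $n$-links. Hence some term $\bY$ on the right has $J_\bY=J_\bX$. Its category $\cB_1$ is ribbon equivalent to $\cC$ by Lemma~\ref{lem:compare}(ii). Then $\dim\cB_1=\dim\cC=\dim\cD$, so $\cB_1=\cD$.
\end{proof}

\subsection{Homology spheres}
Here only one framing of each knot is available, and we use the scalars $\lambda_j$ of Theorem~\ref{thm:independence}. The next lemma recovers the missing twist.

\begin{lemma}\label{lem:framing}
Let $\bX=(\cC;X)$ and $\bY=(\cB;Y)$ be markings of positive categories by one simple object. Assume that $\cC$ is modular, $\Inv(\cC)$ is trivial, and $\dim\cB\le\dim\cC$. If $\theta_X^{-w}J_\bX=\theta_Y^{-w}J_\bY$ on all links, then $\theta_X=\theta_Y$.
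\end{lemma}

\begin{proof}
Let $\lambda=\theta_X/\theta_Y$ have order $N$. Let $\mathcal P$ be the positive ribbon category $\Vect_{\ZZ/N}$ with braiding $\lambda^{xy}$. Its generator $g$ has twist $\lambda$ and link invariant $\lambda^w$. So $Y\boxtimes g$ has link invariant $J_\bX$. Let $\cB_1\subseteq\cB\boxtimes\mathcal P$ be the subcategory it generates. Lemma~\ref{lem:compare}(ii) gives a dominant ribbon functor $\Phi:\cB_1\to\cC$.

Put $\cB_0=\cB_1\cap(\cB\boxtimes\one)$. It contains $W\otimes W^*$ for every simple $W\in\cB_1$. So the subcategory generated by $\Phi(\cB_0)$ contains $Z\otimes Z^*$ for every simple $Z\in\cC$. Since $\cC_{\mathrm{pt}}=\Vect$, this subcategory is $\cC$ by~(F2). By~(F4), $\dim\cB_0\ge\dim\cC\ge\dim\cB$, so $\cB_0=\cB\boxtimes\one$. Therefore
\begin{equation*}
\one\boxtimes g\subseteq(Y^*\boxtimes\one)\otimes(Y\boxtimes g)
\end{equation*}
lies in $\cB_1$. Its image under $\Phi$ is an invertible object of $\cC$ with twist $\lambda$, so $\lambda=1$.
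\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uncolored}\textup{(ii)}]
The unknot gives $S^3$, so $\dim\cC=\dim\cD$. For a knot $K$ with any framing, let $M$ be the result of $+1$ surgery on it. By~\eqref{eq:surgery},
\begin{equation*}
\frac{Z_\cC(M)}{Z_\cC(S^3)}=\frac1{\Delta_+}\sum_{X\in\Irr(\cC)}d(X)\,\theta_X\cdot\theta_X^{-w(K)}\RT_\cC(K;X).
\end{equation*}
Expand this expression and the one for $\cD$ by Lemma~\ref{lem:expand}. Each side becomes a combination of functions $\theta_Y^{-w}J_\bY$, with coefficients that are positive multiples of $\theta_Y/\Delta_+$. Collect the functions that agree on all links. For $n=1$ the value of $\widehat J$ on the zero-framed unknot is $d(Y)^2$, so distinct functions remain distinct after multiplication by $\delta$. By Theorem~\ref{thm:independence}, with $\lambda=\theta_Y^{-1}$, the collected functions are linearly independent on framed knots.

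Let $X$ be a simple generator of $\cC$ and put $\bX=(\cC;X)$. By Lemma~\ref{lem:framing}, every term whose function equals $\theta_X^{-w}J_\bX$ has $\theta_Y=\theta_X$, and hence $J_\bY=J_\bX$. On the side of $\cC$ the coefficients of these terms have the same argument, so their sum is nonzero. Thus such a term also occurs on the side of $\cD$. Its category is ribbon equivalent to $\cC$ by Lemma~\ref{lem:compare}(ii), and equals $\cD$ because the dimensions agree.
\end{proof}

\subsection{Physical meaning}
A unitary anyon theory is fixed by the amplitudes of $r$ closed worldlines, where $r$ counts the generators of its group of abelian anyons. The non-abelian part of the theory may call for more complicated knotting, but never for more worldlines. The same number bounds the first homology of the closed spacetimes that are needed, since $H_1(M_L,\ZZ)$ is generated by the $r$ meridians of $L$. In the examples of~\cite{LT}, the group of abelian anyons and the first homology of the separating manifold are both $(\ZZ/p)^3$. When there are no nontrivial abelian anyons, spacetimes with the homology of $S^3$ detect the whole theory.

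\end{document}
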